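\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,cite}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Relaxation and the Zeno effect]{Relaxation and the Zeno effect for the $1d$ NLS with an absorbing delta potential}
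\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on the line with unit density at infinity, an arbitrary power nonlinearity, and an absorbing delta potential. We prove that all even solutions of finite energy, whatever their size, relax near the origin to the same steady inflow, which is joined to the background by rarefaction waves. For a purely imaginary potential, this inflow is a plane wave up to an explicit critical strength and a piece of a gray soliton beyond it. Convergence of the profile holds in the mean in time in the first case and as $t\to\infty$ in the second. In both cases the rate at which mass is absorbed converges. Its limit increases up to the critical strength and then decreases to zero. This proves the macroscopic Zeno effect, and the mean-field phase transition predicted by Sels and Demler, for a condensate with a point loss.
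\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of the defocusing nonlinear Schr\"odinger equation (NLS) with a point absorber,
\begin{equation}\label{nls}
\begin{cases}
i\partial_t u=-\tfrac12\partial_x^2u+(q-i\gamma)\delta_0u+f(|u|^2)u,\\
u|_{t=0}=u_0,
\end{cases}
\qquad f(\rho)=\tfrac1\sigma(\rho^\sigma-1),
\end{equation}
for $t\geq0$ and $x\in\R$. The parameter $\gamma>0$ is the strength of the absorber, $q\geq0$ allows for an additional repulsive barrier, and $\sigma>0$ is arbitrary. We require $|u|\to1$ as $|x|\to\infty$, and $f$ is normalized so that the speed of sound at infinity is $1$. The choice $\sigma=1$ gives the Gross--Pitaevskii equation. Since
\[
\partial_t|u|^2+\partial_x\Im(\bar u\,\partial_xu)=-2\gamma|u(t,0)|^2\delta_0,
\]
mass is removed at the \emph{absorption rate} $2\gamma|u(t,0)|^2$.

Equation \eqref{nls} models an elongated Bose--Einstein condensate from which atoms are ejected by a focused electron beam \cite{BKPO,BLS,MSB}. A stronger beam may eject \emph{fewer} atoms. This phenomenon, called the macroscopic Zeno effect, was exhibited for steady flows by Zezyulin, Konotop, Barontini, and Ott \cite{ZKBO} and was observed experimentally in \cite{BLS}.

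Sels and Demler \cite{SD} considered \eqref{nls} with $\sigma=1$, $q=0$, and $u_0\equiv1$. They wrote down two families of steady inflows, built from plane waves and from gray soliton halves. On the basis of simulations and a formal self-similar solution, they predicted that $u$ approaches the first family if $\gamma<\tfrac23$ and the second if $\gamma>\tfrac23$. See \cite{KD,WMOF} for further work on this transition. Both families exist for every $\gamma$, so the stationary problem does not decide which state appears. We know of no proof that the solution approaches a steady state, or that its absorption rate converges, for any $\gamma>0$.

We will answer these questions for all $\sigma$, $\gamma$, $q$ as above and all data in the even energy space
\[
\X=\{u\in H^1_{\rm loc}(\R):\ u\text{ is even},\ \partial_xu\in L^2,\ 1-|u|^2\in L^2\}.
\]

Let us first explain which steady state to expect. Regard $|u|^2$ as the density of a fluid and the derivative of the phase as its velocity. For even solutions, the delta potential forces the velocity at $x=0+$ to equal $-\gamma$. Suppose that near the origin the flow becomes steady, with density $nr$ at the absorber, and with density $n$, sound speed $c=n^{\sigma/2}$, and inflow speed $s$ at a large fixed distance. Constancy of the current gives $s=\gamma r$, and the first integral of the stationary equation gives a second relation. The steady region must also be joined to the fluid at rest by an outgoing rarefaction wave of the Euler equations. This is possible when $s=\frac2\sigma(1-c)$ and $s\leq c$. Writing $F(y)=\int_1^yf(\rho)\,d\rho$, we are led to the following.

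\begin{definition}[Admissible pair]\label{D:adm}
We call $(c,r)\in(0,1)\times(0,1]$ admissible if
\begin{equation}\label{adm}
c+\tfrac\sigma2\gamma r=1,\qquad 2c^2F(r)=r\bigl[q^2+\gamma^2(1-r)^2\bigr],\qquad \gamma r\leq c.
\end{equation}
For such a pair we put $n=c^{2/\sigma}$ and $s=\gamma r$.
\end{definition}

An admissible pair determines an even steady solution $e^{-i\mu t}Q(x)$ with $Q(0)=\sqrt{nr}$ and $|Q(\pm\infty)|^2=n$ (see Section~\ref{S:steady}). If $r=1$, then $Q=\sqrt n\,e^{-i\gamma|x|}$. If $r<1$, then $Q$ is a piece of a gray soliton on each half-line. The pair also determines the density profile
\[
\varrho(\xi)=\Bigl(\frac{2+\sigma\min\{1,\max\{c-s,|\xi|\}\}}{2+\sigma}\Bigr)^{2/\sigma},
\]
which equals $n$ for $|\xi|\leq c-s$ and equals $1$ for $|\xi|\geq1$. The critical strength is
\[
\gamma_c=\tfrac{2}{2+\sigma}.
\]

\begin{theorem}[Relaxation to the steady inflow]\label{T}
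Fix $\sigma>0$, $\gamma>0$, and $q\geq0$. There is exactly one admissible pair $(c,r)$, and $r=1$ if and only if $q=0$ and $\gamma\leq\gamma_c$.

For each $u_0\in\X$, equation \eqref{nls} has a unique solution with $u-u_0\in C([0,\infty);H^1)$. Write $u(t,0)=|u(t,0)|e^{i\theta(t)}$. Then the following hold.
\begin{itemize}
\item[(i)] The absorption rate converges to $\Lambda:=2ns$ as $t\to\infty$, and
\[
\int_0^\infty\bigl|2\gamma|u(t,0)|^2-\Lambda\bigr|^2\,dt<\infty.
\]
\item[(ii)] For $t\geq1$ we have $\bigl\||u(t,t\xi)|^2-\varrho(\xi)\bigr\|_{L^2_\xi(\R)}\lesssim t^{-1/2}$.
\item[(iii)] If $r<1$, then $e^{-i\theta(t)}u(t)\to Q$ uniformly on compact sets as $t\to\infty$.
\item[(iv)] If $r=1$, then for all $L>0$ and $T\geq1$,
\[
\frac1T\int_0^T\|e^{-i\theta(t)}u(t)-Q\|_{H^1(-L,L)}^2\,dt\lesssim_L
\begin{cases}T^{-1/2},&\gamma<\gamma_c,\\ T^{-2/5},&\gamma=\gamma_c.\end{cases}
\]
\end{itemize}
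\end{theorem}

The limit $\Lambda$ does not depend on $u_0$. Its dependence on $\gamma$ is as follows.

\begin{corollary}[Zeno effect]\label{C}
Let $q=0$. Then $\Lambda$ is a continuous function of $\gamma$. On $(0,\gamma_c]$ it equals $2\gamma(1-\frac\sigma2\gamma)^{2/\sigma}$ and is strictly increasing. On $[\gamma_c,\infty)$ it is strictly decreasing, and $\gamma\Lambda\to\frac4{\sigma+1}$ as $\gamma\to\infty$.
\end{corollary}

For $\sigma=1$ and $q=0$ we recover the value $\gamma_c=\frac23$ of \cite{SD}. Above this value, \eqref{adm} gives
\[
c=\sqrt{\gamma^2+2\gamma}-\gamma,\qquad \Lambda=2c^4/\gamma,\qquad Q(x)=\bigl[s-ib\tanh(b|x|)\bigr]e^{-is|x|},
\]
with $s=c^2/\gamma$ and $b=\sqrt{c^2-s^2}$.

\begin{remark}
The theorem covers the datum $u_0\equiv1$. It is false without the symmetry assumption: for $\sigma=1$, the black soliton $\tanh x$ is a stationary solution from which nothing is absorbed.

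Part (iv) gives convergence of the profile along a set of times of density one. We do not prove that the exceptional times can be removed. Parts (i) and (ii) involve no exceptional times.
\end{remark}

The closest rigorous results known to us concern conservative equations. Asymptotic stability of the dark solitons of the Gross--Pitaevskii equation was proved in \cite{BGS} for small perturbations in the energy space. Inverse scattering gives long-time asymptotics for the cubic equation on a nonzero background \cite{CJ}, for step data that generate rarefaction waves \cite{J}, and for even solutions of the focusing equation with a real delta potential \cite{DP}. For a real delta potential on a nonzero background, the Cauchy problem and the stability of black solitons were treated in \cite{ILR}. Theorem~\ref{T} uses neither smallness nor integrability, and it requires no spectral hypothesis.

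Our main tool is a relative energy. The method goes back to Dafermos \cite{Da} and DiPerna \cite{Di}, and it is classical that the expansion in a rarefaction wave contributes a favorable sign. Versions for NLS and for capillary fluids appear in \cite{LZ,GLT,BGL}. We write it in terms of the quotient $w=u/U$ of the solution by a comparison flow, a device used by Lassoued and Mironescu \cite{LM} for Ginzburg--Landau minimizers. Smoothed rarefaction waves, and their superposition with a boundary layer, are familiar from the theory of viscous gases \cite{MN,KZ}.

Two features of \eqref{nls} make this method effective for large data and for all time. First, $w$ obeys a Neumann condition, so the only boundary term in the energy balance is a damping of the density at the absorber. Second, the fluid speeds up as it approaches the origin, both in the rarefaction wave and in the soliton. The comparison flow therefore expands everywhere, and the bulk terms have a good sign as well.

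The plan of the paper is the following.
\begin{itemize}
\item Section~\ref{S:prelim} fixes notation, states the local theory, and constructs $Q$.
\item Section~\ref{S:energy} proves the relative energy identity and global existence.
\item Section~\ref{S:flow} builds the comparison flow.
\item Section~\ref{S:proof} proves Theorem~\ref{T} and Corollary~\ref{C}.
\item Appendix~\ref{S:local} contains the proof of the local theory.
\end{itemize}

\section{Notation and Preliminaries}\label{S:prelim}

Constants implicit in $\lesssim$ and $\mathcal O$ may depend on $\sigma,\gamma,q$, and $u_0$. Any other dependence is shown by a subscript. From here on we identify even functions with functions on $\R_+=(0,\infty)$, and spatial norms and integrals refer to $\R_+$. The delta potential then becomes the boundary condition
\begin{equation}\label{bc}
u_x(t,0)=(q-i\gamma)u(t,0).
\end{equation}
We fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. The function
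\begin{equation}\label{m}
m(x)=\exp\{(q-i\gamma)x\chi(x)\}
\end{equation}
satisfies \eqref{bc}, never vanishes, and equals $1$ for $x\geq1$.

Direct computation gives
\begin{equation}\label{F-id}
\sigma F(y)=\tfrac{y^{\sigma+1}-1}{\sigma+1}-(y-1),\qquad(\sigma+1)F(y)-yf(y)=1-y.
\end{equation}
By Taylor's formula,
\begin{equation}\label{h}
F(y)=\tfrac12(1-y)^2h(y),\qquad h(y)=2\int_0^1(1-\tau)(1-\tau+\tau y)^{\sigma-1}\,d\tau.
\end{equation}
The function $h$ is continuous and positive on $[0,\infty)$, with $h(0)=\frac2{\sigma+1}$ and $h(1)=1$. For $y>0$,
\begin{equation}\label{h-mono}
\tfrac{d}{dy}[yh(y)]=2\int_0^1(1-\tau)(1-\tau+\tau y)^{\sigma-2}(1-\tau+\sigma\tau y)\,d\tau>0.
\end{equation}
By \eqref{h}, $F(y)$ is comparable to $(1-y)^2$ on bounded sets. As $F(y)\gtrsim y$ for $y\geq2$, we also have
\begin{equation}\label{F-coer}
(\sqrt y-1)^2\lesssim F(y)\quad\text{and}\quad|y-1|\lesssim F(y)^{1/2}+F(y)\quad\text{for all }y\geq0.
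\end{equation}

\subsection{The local Cauchy problem}

If $u\in\X$, then $|u|-1\in H^1$, and so $u$ is bounded. A \emph{solution} on an interval $I\ni t_0$ is a distributional solution of the equation in \eqref{nls} with $u(t_0)\in\X$ and $u-u(t_0)\in C(I;H^1)$. We call it \emph{regular} if in addition $u_t,u_{xx}\in C(I;L^2)$ and \eqref{bc} holds.

\begin{proposition}\label{P:local}
Each $u_0\in\X$ gives rise to a unique maximal solution on an interval $[0,T_*)$. If $T_*<\infty$, then $\|u_x(t)\|_{L^2}+\|1-|u(t)|^2\|_{L^2}$ is unbounded on $[0,T_*)$.

Every compact subinterval of $[0,T_*)$ is a finite union of intervals $I$ on which there are regular solutions $u^k$ with $u^k-u\to0$ in $C(I;H^1)$.
\end{proposition}

We prove this in Appendix~\ref{S:local}.

\subsection{Steady inflows}\label{S:steady}

Here we show only that admissible pairs exist. Their uniqueness will be deduced from the dynamics in Section~\ref{S:proof}.

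\begin{lemma}\label{L:exist}
An admissible pair with $r=1$ exists if and only if $q=0$ and $\gamma\leq\gamma_c$. In all other cases there is an admissible pair with $r<1$. If $0<r<1$ and $c>0$, the second relation in \eqref{adm} implies $\gamma r<c$.
\end{lemma}

\begin{proof}
For $r=1$, \eqref{adm} says that $q=0$ and $c=1-\frac\sigma2\gamma\geq\gamma$. This gives the first claim. For $r<1$, the second relation in \eqref{adm}, together with \eqref{h} and \eqref{h-mono}, yields
\begin{equation}\label{subsonic}
(\gamma r)^2\leq c^2rh(r)<c^2,
\end{equation}
which is the third claim. Finally, the continuous function
\[
(0,1)\ni r\mapsto\tfrac\sigma2\gamma r+\Bigl(\frac{r[q^2+\gamma^2(1-r)^2]}{2F(r)}\Bigr)^{1/2}
\]
tends to $0$ as $r\to0$. As $r\to1$, it tends to $\infty$ if $q>0$ and to $\gamma/\gamma_c$ if $q=0$. In the remaining cases it therefore takes the value $1$, and we let $c$ be the second summand.
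\end{proof}

Until the uniqueness is proved, $(c,r)$ denotes any fixed admissible pair. Define $W$ by
\[
W(ny)=nc^2F(y)-\frac{ns^2(1-y)^2}{2y}=\frac{n(1-y)^2}{2y}\bigl[c^2yh(y)-s^2\bigr],\qquad y>0.
\]
With $\mu=f(n)+\frac12s^2$, differentiation and \eqref{adm} give
\begin{equation}\label{W}
W'(\rho)=f(\rho)+\tfrac12(ns/\rho)^2-\mu,\qquad W(nr)=\tfrac12q^2nr.
\end{equation}
We set $Q=Re^{i\Theta}$, where
\begin{equation}\label{R}
R''=2RW'(R^2),\quad R(0)=\sqrt{nr},\quad R'(0)=qR(0),\quad\Theta(x)=-\int_0^x\frac{ns}{R^2}.
\end{equation}

\begin{lemma}\label{L:Q}
The function $Q$ is defined on $[0,\infty)$, and $e^{-i\mu t}Q$ solves the equation on $\R_+$ and satisfies \eqref{bc}. If $r=1$, then $Q=\sqrt n\,e^{-i\gamma x}$. If $r<1$, then $\Theta''>0$ on $(0,\infty)$, and $R^2-n$ and $\Theta'+s$ decay exponentially, as do all their derivatives.
\end{lemma}

\begin{proof}
If $r=1$, then $q=0$ and $W'(n)=0$, so $R$ is constant.

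Let $r<1$. By \eqref{W} and \eqref{R}, we have $\frac12(R')^2=W(R^2)$. By \eqref{h-mono} and \eqref{subsonic}, $W$ is positive on $(nr,n)$ and has a nondegenerate double zero at $n$. If $q=0$, then \eqref{h-mono} also gives $W'(nr)>0$, so that $R''(0)>0$. In either case $R'>0$ on $(0,\infty)$, and $R$ tends to $\sqrt n$ exponentially fast. The ODE gives the decay of the derivatives, and $\Theta''=2nsR'/R^3>0$.

The stationary equation for $Q$ is equivalent to $(R^2\Theta')'=0$ together with
\[
-\tfrac12R''+[\tfrac12(\Theta')^2+f(R^2)]R=\mu R,
\]
and both hold by \eqref{W} and \eqref{R}. Lastly, $Q'(0)/Q(0)=q-is/r=q-i\gamma$.
\end{proof}

\section{The relative energy}\label{S:energy}

\begin{definition}
A comparison flow on a time interval $I$ is a function $U$ that satisfies \eqref{bc}, has $|U|$ bounded above and below by positive constants, and obeys $U-1\in C^\infty(I;H^k)$ for every $k$. Its density, velocity, and defect are
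\[
N=|U|^2,\qquad V=\Im\frac{U_x}{U},\qquad S=\frac{iU_t+\frac12U_{xx}}{U}-f(N).
\]
We measure the defect by $\eps(t)=\|\Im S(t)\|_{L^2\cap L^\infty}+\|S_x(t)\|_{L^2\cap L^\infty}$.
\end{definition}

Note that $V(t,0)=-\gamma$. Writing $U$ in polar form, we find
\begin{equation}\label{madelung}
2\Im S=\frac{N_t+(NV)_x}{N},\qquad
-\Re S_x=V_t+VV_x+\partial_x\Bigl[f(N)-\frac{(\sqrt N)_{xx}}{2\sqrt N}\Bigr].
\end{equation}

Given a solution $u$, we put $w=u/U$ and
\[
\K=\tfrac12N|w_x|^2,\qquad\PP=N^{\sigma+1}F(|w|^2),\qquad\E(t)=\int(\K+\PP)\,dx.
\]
These quantities make sense even where $u$ vanishes. By \eqref{F-coer}, we have $\||w|-1\|_{H^1}^2\lesssim\E$. In view of \eqref{h}, it follows that
\begin{equation}\label{coer}
\E\leq E\quad\implies\quad\|w\|_{L^\infty}+\|w_x\|_{L^2}+\|1-|w|^2\|_{L^2}\lesssim_E1.
\end{equation}
In this section, constants also depend on the upper and lower bounds for $N$.

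\begin{proposition}[Relative energy identity]\label{P:energy}
Let $u$ be a solution and $U$ a comparison flow on $I$. Then
\begin{equation}\label{identity}
\begin{aligned}
\frac{d\E}{dt}&+\gamma\PP(t,0)+\int V_x\,(2\K+\sigma\PP)\,dx\\
&=\int\bigl\{2N^{\sigma+1}(1-|w|^2)\Im S-N\Im(w\bar w_xS_x)\bigr\}\,dx.
\end{aligned}
\end{equation}
The right-hand side is $\mathcal O(\eps(t)[1+\E(t)])$.
\end{proposition}

\begin{proof}
The energy $\E$ and all the other terms in \eqref{identity} are continuous under $H^1$ perturbations of $u$. By Proposition~\ref{P:local}, the integrated form of the identity therefore follows from the case of regular solutions, which we now consider.

Since $u$ and $U$ both obey \eqref{bc}, we have $w_x(t,0)=0$. Substituting $u=Uw$ in the equation gives
\begin{equation}\label{w-eq}
w_t=iZ-Vw_x+iSw,\qquad Z:=\tfrac1{2N}(Nw_x)_x-N^\sigma f(|w|^2)w,
\end{equation}
where we used $f(N|w|^2)-f(N)=N^\sigma f(|w|^2)$. We take difference quotients of $\E$ and integrate by parts using the Neumann condition. This yields
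\begin{equation}\label{dE}
\frac{d\E}{dt}=\int\frac{N_t}{N}\bigl[\K+(\sigma+1)\PP\bigr]\,dx-2\Re\int N\bar Zw_t\,dx.
\end{equation}

We insert \eqref{w-eq} in the last integral. The term $iZ$ contributes nothing. For the term $-Vw_x$, we use
\[
2N\Re(\bar Zw_x)=N^{-1}(N\K)_x-N^{\sigma+1}\partial_xF(|w|^2).
\]
As $\K(t,0)=0$ and $V(t,0)=-\gamma$, the contribution of this term is
\[
-\gamma\PP(t,0)+\int\Bigl\{\Bigl[\frac{VN_x}{N}-V_x\Bigr]\K+\Bigl[(\sigma+1)\frac{VN_x}{N}+V_x\Bigr]\PP\Bigr\}\,dx.
\]
By \eqref{madelung}, its sum with the first integral in \eqref{dE} equals
\begin{equation}\label{piece1}
-\gamma\PP(t,0)-\int V_x(2\K+\sigma\PP)\,dx+2\int\bigl[\K+(\sigma+1)\PP\bigr]\Im S\,dx.
\end{equation}
After one more integration by parts, the term $iSw$ contributes
\begin{equation}\label{piece2}
-2\int\bigl[\K+N^{\sigma+1}|w|^2f(|w|^2)\bigr]\Im S\,dx-\int N\Im(w\bar w_xS_x)\,dx.
\end{equation}
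Adding \eqref{piece1} and \eqref{piece2} and applying \eqref{F-id}, we obtain \eqref{identity}.

By \eqref{F-coer}, we have $|1-|w|^2|\lesssim\PP^{1/2}+\PP$ and $|ww_x|\lesssim(1+\PP^{1/2})\K^{1/2}$. The final claim now follows from H\"older's inequality.
\end{proof}

\begin{corollary}\label{C:global}
Every solution with $u_0\in\X$ exists for all $t\geq0$.
\end{corollary}

\begin{proof}
Take for $U$ the time-independent function $m$ in \eqref{m}. Then \eqref{identity} gives $\frac{d}{dt}\E\lesssim1+\E$, so $\E$ is bounded on bounded time intervals. By \eqref{coer}, so is the quantity in the blowup criterion of Proposition~\ref{P:local}.
\end{proof}

\section{An expanding comparison flow}\label{S:flow}

To exploit \eqref{identity} for all time, we need a comparison flow with $V_x\geq0$ and $\eps\in L^1_t$. We obtain one by attaching a rarefaction wave with rounded corners to $Q$.

Put $\lambda_0=c-s\in[0,1)$. For $\lambda\in[\lambda_0,1]$, let
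\[
\nn(\lambda)=\Bigl(\frac{2+\sigma\lambda}{2+\sigma}\Bigr)^{2/\sigma},\qquad\vv(\lambda)=\frac{2(\lambda-1)}{2+\sigma}.
\]
The first relation in \eqref{adm} shows that $(\nn,\vv)$ runs from $(n,-s)$ at $\lambda=\lambda_0$ to $(1,0)$ at $\lambda=1$. From $\vv+\nn^{\sigma/2}=\lambda$ and $\nn\vv'=\nn^{\sigma/2}\nn'$ we get
\begin{equation}\label{simple}
(\nn\vv)'=\lambda\nn',\qquad\vv\vv'+[f(\nn)]'=\lambda\vv'.
\end{equation}

Choose a smooth nondecreasing $\psi$ with $\psi(y)=0$ for $y\leq0$ and $\psi(y)=y$ for $y\geq1$. Fix $T_0\geq1$ with $(1-\lambda_0)T_0^{2/3}>2$. For $t\geq T_0$, define
\[
\lambda(t,x)=\begin{cases}
\lambda_0+t^{-2/3}\psi\bigl(t^{-1/3}(x-\lambda_0t)\bigr),&x\leq\frac12(1+\lambda_0)t,\\[2pt]
1-t^{-2/3}\psi\bigl(t^{-1/3}(t-x)\bigr),&x\geq\frac12(1+\lambda_0)t.
\end{cases}
\]
Both formulas equal $x/t$ near the junction, so $\lambda$ is smooth. It is nondecreasing in $x$ and takes values in $[\lambda_0,1]$. Outside the set
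\[
\Omega_t=[\lambda_0t,\lambda_0t+t^{1/3}]\cup[t-t^{1/3},t]
\]
it coincides with $\min\{1,\max\{\lambda_0,x/t\}\}$. We now set
\begin{equation}\label{U}
N=\tfrac1nR^2\,\nn(\lambda),\qquad V=\vv(\lambda)+\Theta'+s,\qquad U=\sqrt N\exp\Bigl\{-i\int_x^\infty V\,dy\Bigr\}.
\end{equation}

\begin{proposition}\label{P:flow}
The function $U$ is a comparison flow on $[T_0,\infty)$ with the following properties.
\begin{itemize}
\item[(a)] On $[0,\lambda_0t]$, $U(t)$ is a unimodular constant times $Q$.
\item[(b)] $V_x\geq\Theta''\geq0$.
\item[(c)] $\eps(t)\lesssim t^{-3/2}$.
\item[(d)] $\|N(t)-\varrho(\cdot/t)\|_{L^2}\lesssim1$.
\end{itemize}
\end{proposition}

\begin{proof}
For $x\leq\lambda_0t$ we have $N=R^2$ and $V=\Theta'$, which proves (a). Since $\lambda=\lambda_0$ and $\lambda_x=0$ at $x=0$, even when $\lambda_0=0$, the function $U$ inherits \eqref{bc} from $Q$. We have $nr\leq N\leq1$. For $x\geq t$ we have $N=R^2/n$ and $V=\Theta'+s$, so Lemma~\ref{L:Q} gives the required decay of $U-1$. Property (b) follows from $\vv'>0$ and $\lambda_x\geq0$. Property (d) follows from
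\[
|N-\varrho(x/t)|\lesssim|R^2-n|+t^{-2/3}\mathbf 1_{\Omega_t}.
\]

For (c), let $B=\lambda_t+\lambda\lambda_x$. This vanishes outside $\Omega_t$. On the two components of $\Omega_t$, writing $y$ for the argument of $\psi$, we compute
\[
B=\pm t^{-5/3}\bigl[\psi\psi'-\tfrac23\psi-\tfrac13y\psi'\bigr].
\]
Consequently,
\begin{equation}\label{lambda-bds}
|B|+|B_x|+|\lambda_{xxx}|+|\lambda_x\lambda_{xx}|\lesssim t^{-5/3}\mathbf 1_{\Omega_t},\qquad|\lambda_x|\lesssim t^{-1}\mathbf 1_{[0,t]}.
\end{equation}

Let us first evaluate the right-hand sides in \eqref{madelung} with $(N,V)$ replaced by $(\nn(\lambda),\vv(\lambda))$. By \eqref{simple}, they are
\[
\frac{\nn'(\lambda)}{\nn(\lambda)}B\quad\text{and}\quad\vv'(\lambda)B+\mathcal O\bigl(|\lambda_{xxx}|+|\lambda_x\lambda_{xx}|+|\lambda_x|^3\bigr).
\]
By \eqref{lambda-bds}, these two functions and the $x$-derivative of the first are
\[
\mathcal O\bigl(t^{-5/3}\mathbf 1_{\Omega_t}+t^{-3}\mathbf 1_{[0,t]}\bigr).
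\]
As $|\Omega_t|=2t^{1/3}$, their norms in $L^2\cap L^\infty$ are $\mathcal O(t^{-3/2})$. If $r=1$, the replacement changes nothing and (c) is proved.

If $r<1$, then $\lambda_0>0$ by Lemma~\ref{L:exist}. For $x\leq\lambda_0t$, the pair $(N,V)$ belongs to the exact solution $e^{-i\mu t}Q$, so $\Im S$ and $S_x$ vanish by \eqref{madelung}. For $x\geq\lambda_0t$, Lemma~\ref{L:Q} and the boundedness of the derivatives of $\lambda$ show that the replacement alters $\Im S$ and $S_x$ by $\mathcal O(e^{-\alpha x})$ for some $\alpha>0$. This adds $\mathcal O(e^{-\alpha\lambda_0t})$ to $\eps(t)$.
\end{proof}

\section{Proof of relaxation}\label{S:proof}

Let $u$ be the global solution with data $u_0\in\X$, and let $w$ and $\E$ be formed with the flow \eqref{U}. The interval $[0,T_0]$ makes a finite contribution to each estimate in Theorem~\ref{T}, so we restrict attention to $t\geq T_0$.

\begin{lemma}\label{L:bounds}
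Uniformly for $t\geq T_0$,
\begin{equation}\label{uniform}
\|u\|_{L^\infty}+\|w_x\|_{L^2}+\||u|^2-N\|_{L^2}\lesssim1.
\end{equation}
In addition,
\begin{equation}\label{dissipation}
\int_{T_0}^\infty\bigl(|u(t,0)|^2-nr\bigr)^2\,dt+\int_{T_0}^\infty\!\!\int\Theta''|w_x|^2\,dx\,dt<\infty.
\end{equation}
For each $L>0$, the function $u$ is uniformly continuous on $[T_0,\infty)\times[0,L]$.
\end{lemma}

\begin{proof}
Propositions~\ref{P:energy} and \ref{P:flow} give
\[
\frac{d\E}{dt}+\gamma\PP(t,0)+2\int\Theta''\K\,dx\leq Ct^{-3/2}(1+\E).
\]
By Gronwall's inequality $\E$ is bounded, and \eqref{uniform} follows from \eqref{coer}. We then integrate the inequality in time. Since $u$ is bounded and $N(t,0)=nr$, we have $\PP(t,0)\gtrsim(|u(t,0)|^2-nr)^2$, and we obtain \eqref{dissipation}.

As $U_x$ is bounded, \eqref{uniform} implies $\|u(t)\|_{H^1(0,L+1)}\lesssim_L1$. This gives uniform continuity in $x$. Next, let $\phi\in C_c^\infty(0,1)$ have integral one. For $x\in[0,L]$ and $0<\delta\leq1$, put $\phi_\delta=\delta^{-1}\phi((\cdot-x)/\delta)$. The $H^1$ bound and the equation give
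\[
\Bigl|u(t,x)-\int\phi_\delta u(t)\Bigr|\lesssim_L\delta^{1/2},\qquad\Bigl|\frac d{dt}\int\phi_\delta u(t)\Bigr|\lesssim_L\delta^{-3/2}.
\]
Choosing $\delta=|t-t'|^{1/2}$, we get $|u(t,x)-u(t',x)|\lesssim_L|t-t'|^{1/4}$ for $|t-t'|\leq1$.
\end{proof}

We will use twice that a uniformly continuous function in $L^2(T_0,\infty)$ tends to zero at infinity.

\begin{proof}[Proof of Theorem~\ref{T}(i)--(iii)]
By Lemma~\ref{L:bounds}, the function $|u(t,0)|^2-nr$ is square integrable and uniformly continuous. As $2\gamma nr=\Lambda$, this proves (i). Part (ii) follows from \eqref{uniform}, Proposition~\ref{P:flow}(d), and the change of variables $x=t\xi$.

Now let $r<1$, so that $\lambda_0>0$. Fix $0<\delta<L$ and put $\omega=u/Q$. For large $t$, Proposition~\ref{P:flow}(a) gives $|\omega_x|=|w_x|$ on $[0,L]$. By Lemma~\ref{L:Q}, $\Theta''$ has a positive lower bound on $[\delta,L]$. Lemma~\ref{L:bounds} therefore shows that
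\[
t\mapsto\sup_{\delta\leq x\leq L}|\omega(t,x)-\omega(t,\delta)|
\]
is square integrable and uniformly continuous, so it tends to zero. By \eqref{uniform}, the oscillation of $\omega(t)$ on $[0,\delta]$ is $\mathcal O(\delta^{1/2})$. As $\delta$ is arbitrary, $\omega(t,x)-\omega(t,0)\to0$ uniformly on $[0,L]$. Finally,
\[
e^{-i\theta(t)}\omega(t,0)=|u(t,0)|/\sqrt{nr}\to1
\]
by (i). This proves (iii).
\end{proof}

When $r=1$ we have $\Theta''=0$, and \eqref{dissipation} controls only the density at the origin. We pass from this to control on intervals by a virial identity. In this case $q=0$ and $s=\gamma\leq c$. We write
\[
\rho=|u|^2,\qquad\eta=\rho-n,\qquad\nu=2\sqrt{c^2-\gamma^2},
\]
and we introduce the nonnegative quantity
\[
\D=|u_x+i\gamma u|^2+\sigma n^{\sigma+1}F(\rho/n).
\]

\begin{lemma}[Virial identity]\label{L:virial}
Suppose $r=1$. Let $a\in C_c^\infty([0,\infty))$ be real with $a(0)=0$, and set
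\[
J(t)=\int a\,\bigl\{\Im[\bar u(u_x+i\gamma u)]+\gamma\eta\bigr\}\,dx.
\]
Then
\begin{equation}\label{virial}
\frac{dJ}{dt}=\int a'\D\,dx+\tfrac14\int(\nu^2a'-a''')\eta\,dx-\tfrac14a''(0)\eta(t,0).
\end{equation}
\end{lemma}

\begin{proof}
As in Proposition~\ref{P:energy}, we may assume that $u$ is regular. Let $j=\Im(\bar uu_x)$. Using $a(0)=0$, which also gives $\int a'\,dx=0$, we find $\frac d{dt}\int a\rho\,dx=\int a'j\,dx$ and
\[
\frac d{dt}\int aj\,dx=\Im\int\bar u_t(2au_x+a'u)\,dx=\int a'\Bigl[|u_x|^2-\tfrac14\rho_{xx}+\tfrac{\rho^{\sigma+1}}{\sigma+1}\Bigr]\,dx.
\]
The functional $J$ differs from $\int a(j+2\gamma\rho)\,dx$ by a constant. By \eqref{F-id} and $n^\sigma=c^2$,
\[
|u_x|^2+2\gamma j+\tfrac{\rho^{\sigma+1}}{\sigma+1}=\D+(c^2-\gamma^2)\eta+\text{const},
\]
and the constant drops out after integration against $a'$. Since $q=0$, condition \eqref{bc} gives $\eta_x(t,0)=0$. Hence
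\[
\int a'\rho_{xx}\,dx=a''(0)\eta(t,0)+\int a'''\eta\,dx,
\]
and \eqref{virial} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}(iv)]
Let $T$ be large. We work on $[T,2T]$ with the parameters
\[
(\kappa,M)=\begin{cases}(\nu,\ \lambda_0T),&\gamma<\gamma_c,\\(T^{-4/15},\ T^{2/3}),&\gamma=\gamma_c.\end{cases}
\]
Here $\nu$ and $\lambda_0$ are positive in the first case and vanish in the second.

We claim that
\begin{equation}\label{local-energy}
\int_0^M(\D+\eta^2)\,dx\lesssim1\quad\text{for }t\in[T,2T].
\end{equation}
Indeed, we have
\[
u_x+i\gamma u=Uw_x+\bigl[\tfrac{N_x}{2N}+i(V+\gamma)\bigr]u,\qquad\eta=(\rho-N)+(N-n).
\]
On $[0,M]$, the sum $|N_x|+|V+\gamma|+|N-n|$ vanishes if $\gamma<\gamma_c$. If $\gamma=\gamma_c$, it is $\mathcal O((1+x)/T)$ by \eqref{lambda-bds}, and so it is bounded in $L^2(0,M)$. The claim now follows from \eqref{uniform} and \eqref{h}.

We apply Lemma~\ref{L:virial} with
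\[
a(x)=\kappa^{-1}(1-e^{-\kappa x})\chi(x/M).
\]
On $[0,\frac M2]$ we have $a'=e^{-\kappa x}$ and $\nu^2a'-a'''=(\nu^2-\kappa^2)e^{-\kappa x}$. On $[\frac M2,M]$ we have $|a^{(k)}|\lesssim\kappa^{-1}M^{-k}$ for $k\leq3$. Moreover $a''(0)=-\kappa$, and $|J|\lesssim\kappa^{-1}M^{1/2}$ by \eqref{local-energy}.

We integrate \eqref{virial} over $[T,2T]$. By the Cauchy--Schwarz inequality, \eqref{dissipation}, and \eqref{local-energy},
\begin{align*}
\int_T^{2T}\!\!\int_0^{M/2}e^{-\kappa x}\D\,dx\,dt
&\lesssim\kappa^{-1}M^{1/2}+\kappa T^{1/2}+T|\nu^2-\kappa^2|\kappa^{-1/2}\\
&\quad+T\kappa^{-1}\bigl(M^{-1}+\nu^2M^{-1/2}\bigr).
\end{align*}
The right-hand side is $\mathcal O(T^{1/2})$ if $\gamma<\gamma_c$ and $\mathcal O(T^{3/5})$ if $\gamma=\gamma_c$.

Since $Q=\sqrt n\,e^{-i\gamma x}$, we have $|\partial_x(u/Q)|^2\leq\D/n$. The fundamental theorem of calculus then gives
\[
\|e^{-i\theta(t)}u(t)-Q\|_{H^1(0,L)}^2\lesssim_L\eta(t,0)^2+\int_0^L\D\,dx.
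\]
For $T$ large we have $L\leq M/2$ and $e^{-\kappa L}\gtrsim_L1$. Summing over dyadic time intervals and using \eqref{dissipation}, we obtain (iv).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T}]
So far the admissible pair was arbitrary. Apply (ii) to the solution with $u_0\equiv1$. It shows that any two admissible pairs have the same profile $\varrho$. This profile is continuous with $\varrho(0)=c^{2/\sigma}$, so the pairs have the same $c$. By \eqref{adm} they also have the same $r$. The characterization of the case $r=1$ now follows from Lemma~\ref{L:exist}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
By \eqref{adm}, we have $\Lambda=\frac4\sigma(1-c)c^{2/\sigma}$ and $\gamma_c\leq c<1$. This expression is strictly decreasing in $c$ on $[\gamma_c,1]$. For $\gamma\leq\gamma_c$ we have $c=1-\frac\sigma2\gamma$, which gives the claims on that interval.

For $q=0$ and $r<1$, Lemma~\ref{L:exist} and \eqref{h} show that admissibility is equivalent to
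\[
c=\gamma\sqrt{r/h(r)},\qquad\frac1\gamma=\Gamma(r):=\tfrac\sigma2r+\sqrt{r/h(r)}.
\]
Thus each $r\in(0,1)$ belongs to an admissible pair for $\gamma=1/\Gamma(r)$. By the uniqueness in Theorem~\ref{T}, $\Gamma$ is injective on $(0,1)$. It is continuous on $[0,1]$ with $\Gamma(0)=0$ and $\Gamma(1)=1/\gamma_c$, so it is strictly increasing.

As $\gamma$ increases from $\gamma_c$ to $\infty$, it follows that $r$ decreases continuously from $1$ to $0$. Since
\[
\tfrac2\sigma\bigl(\tfrac1c-1\bigr)=\tfrac sc=\sqrt{rh(r)},
\]
\eqref{h-mono} shows that $c$ increases strictly and continuously from $\gamma_c$ to $1$. Therefore $\Lambda$ is continuous and strictly decreasing on $[\gamma_c,\infty)$. Finally,
\[
\gamma\Lambda=2n\gamma^2r=2nc^2h(r)\to2h(0)=\tfrac4{\sigma+1}.\qedhere
\]
\end{proof}

\appendix

\section{Local well-posedness}\label{S:local}

We prove Proposition~\ref{P:local} by subtracting a smooth background, as in \cite{Ga}, and applying Kato's fixed point argument \cite{Ka}.

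\subsection{The linear flow}

Let $A=\frac i2\partial_x^2$ on $L^2(\R_+)$, with domain $D(A)$ consisting of the $H^2$ functions that obey \eqref{bc}. This operator is closed and densely defined, and $\Re\int\bar zAz\,dx=-\frac\gamma2|z(0)|^2$. Its adjoint is $-\frac i2\partial_x^2$ with $q-i\gamma$ replaced by $q+i\gamma$, and it satisfies the same identity. By the Lumer--Phillips theorem, $A$ generates a contraction semigroup on $L^2$, and hence also on $D(A)$.

Multiplication by the function $m$ in \eqref{m} is an isomorphism of $L^2$ and of $H^1$. It maps the domain of the Neumann Laplacian onto $D(A)$. The interpolation space $[L^2,D(A)]_{1/2}$ is therefore $H^1$. It follows that $e^{tA}$ is a bounded, strongly continuous semigroup on $H^1$, and that $D(A)$ is dense in $H^1$.

\subsection{Existence and uniqueness}

Mollify $u_0$ on $\R$ and multiply the result by $1-\chi$ on $\R_+$. This produces a bounded smooth function $g$ that vanishes near $0$ and satisfies $u_0-g\in H^1$ and $g'\in H^k$ for all $k$. We look for $u=g+z$ with
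\begin{equation}\label{duhamel}
z(t)=e^{tA}z_0-i\int_0^te^{(t-\tau)A}G(z(\tau))\,d\tau,\qquad G(z)=\Phi(g+z)-\tfrac12g'',
\end{equation}
where $z_0=u_0-g$ and $\Phi(\zeta)=f(|\zeta|^2)\zeta$.

For every $\sigma>0$, the map $\Phi$ is $C^1$ on $\C=\R^2$, and $|\Phi(\zeta)|\lesssim|1-|\zeta|^2|$ on bounded sets. Hence $G$ maps bounded subsets of $H^1$ to bounded subsets of $H^1$, and on such sets it is Lipschitz for the $L^2$ norm.

Consider a large ball of $L^\infty([0,T];H^1)$, intersected with $C([0,T];L^2)$ and equipped with the metric of the latter space. This is a complete metric space. The right-hand side of \eqref{duhamel} is a contraction on it if $T$ is small in terms of $g$ and $\|z_0\|_{H^1}$. By \eqref{duhamel}, the fixed point lies in $C([0,T];H^1)$.

The difference $d$ of two solutions with the same data lies in $C_tH^1(\R)\cap C^1_tH^{-1}(\R)$ and satisfies $\frac{d}{dt}\|d\|_{L^2}^2\lesssim\|d\|_{L^2}^2$ on compact time intervals. This gives uniqueness.

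Suppose that $T_*<\infty$ and that $\|u_x\|_{L^2}+\|1-|u|^2\|_{L^2}$ is bounded on $[0,T_*)$. Then $u$ is bounded, and $G(z)$ is bounded in $L^2$. By \eqref{duhamel}, $z$ is bounded in $L^2$, and hence in $H^1$. The solution then extends past $T_*$, a contradiction.

\subsection{Approximation by regular solutions}

Suppose $z_0\in D(A)$. Gronwall's inequality and \eqref{duhamel} give
\[
\|z(t+\tau)-z(t)\|_{L^2}\lesssim\|z(\tau)-z_0\|_{L^2}\lesssim\tau.
\]
Thus $t\mapsto G(z(t))$ is Lipschitz in $L^2$, and so it belongs to $W^{1,1}((0,T);L^2)$. With data in $D(A)$ and forcing in this class, Duhamel's formula defines an element of $C([0,T];D(A))\cap C^1([0,T];L^2)$; see \cite[Section~4.1]{CH}. So $u$ is regular.

For general $z_0\in H^1$, choose $z_0^k\in D(A)$ with $z_0^k\to z_0$ in $H^1$. The corresponding solutions $z^k$ are bounded in $H^1$ on a common interval $[0,T]$ and converge to $z$ in $C([0,T];L^2)$. They therefore converge uniformly in $(t,x)$. With $u^k=g+z^k$, we have
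\[
\partial_x[\Phi(u^k)-\Phi(u)]=D\Phi(u^k)(z^k-z)_x+[D\Phi(u^k)-D\Phi(u)]u_x.
\]
Since $D\Phi$ is uniformly continuous on bounded sets,
\[
\|G(z^k)-G(z)\|_{H^1}\lesssim\|z^k-z\|_{H^1}+o(1)
\]
uniformly on $[0,T]$. Gronwall's inequality now gives $z^k\to z$ in $C([0,T];H^1)$. The length $T$ can be chosen uniformly for initial times in a compact subset of $[0,T_*)$. This completes the proof of Proposition~\ref{P:local}.

\end{document}
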